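\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Effective Diffusions for Weakly Perturbed Geodesic Flows\\ in Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of nonpositive sectional curvature. We perturb its geodesic flow by a Brownian motion of intensity $\epsilon$ in the velocity. We prove that the only slow variable is the holonomy orbit of the velocity, and that all other degrees of freedom reach equilibrium at an exponential rate at least $c\sqrt\epsilon$. The exponent is best possible in this class of manifolds. In particular, kinetic Brownian motion on a rank one manifold of any dimension has spectral gap at least $c\sqrt\epsilon$, while in higher rank its gap is an explicit multiple of $\epsilon$. No ergodicity or mixing of the geodesic flow is used.
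\end{abstract}

{\it keywords.} averaging, geodesic flow, kinetic Brownian motion, holonomy, enhanced dissipation, nonpositive curvature, positive commutators.

\section{Introduction}

A small random perturbation of a conservative system separates its observables into slow ones and fast ones. To describe the effective motion one has to find all the slow observables, and then to say how long the others take to average out. We do both for perturbed geodesic flows in nonpositive curvature.

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. Denote by $H_1,\dots,H_n$ the standard horizontal vector fields on its orthonormal frame bundle, and by $A_{ij}^*$ the vertical fields generated by the rotations $e_i\wedge e_j$. X.-M.~Li \cite{Li12,Li16} studied the equation
\begin{equation}\label{sde}
du_t=H_1(u_t)\,dt+\sqrt{2\epsilon}\sum_{i<j}A^*_{ij}(u_t)\circ dw^{ij}_t .
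\end{equation}
The velocity $v_t=u_te_1$ is a diffusion on the unit tangent bundle $SM$, now called {\it kinetic Brownian motion} \cite{ABT}. Its generator is
$$\Lc^\epsilon=X+\epsilon\Delta_V ,$$
where $X$ is the geodesic vector field and $\Delta_V$ is the Laplacian of the fibres. The Liouville probability measure is invariant, and we write $T^\epsilon_t$ for the semigroup on $L^2(SM)$.

For large $\epsilon$ the rotation is the fast motion, and the rescaled position converges to Brownian motion on $M$, whatever the metric \cite{Li12,Li16,ABT,RT}. For small $\epsilon$ the fast motion is the geodesic flow itself, and the answer depends on its dynamics.

Some conserved quantities are evident. Let $K\subset O(n)$ be the holonomy group at a frame $u_0$, and $P$ the holonomy bundle through $u_0$. The velocity of a geodesic is parallel, so the map
$$SM\to S^{n-1}/K,\qquad ue\mapsto Ke\qquad(u\in P,\ e\in S^{n-1}),$$
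is constant along geodesics. Functions of this variable will be called {\it parallel}. They correspond to the slow variables used in \cite{Li12} for perturbations of the horizontal Brownian motion. That motion can follow every horizontal curve. A geodesic follows only one, and there is no general reason why it should lose the memory of everything else.

For each fixed $\epsilon$ the semigroup converges exponentially \cite{BT}. On flat tori the rate of order $\sqrt\epsilon$ is known from the theory of active suspensions \cite{AO,CDG}. In strictly negative curvature Drouot \cite{Dr} showed that the eigenvalues converge to the Pollicott--Ruelle resonances as $\epsilon\to0$. For elliptic perturbations of contact Anosov flows, see \cite{TZ}. For a general flow with elliptic noise there are qualitative results in terms of Sobolev eigenfunctions and first integrals \cite{CKRZ,FS}, and quantitative ones which assume a rate of mixing \cite{CDE}.

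In nonpositive curvature flat and hyperbolic behaviour coexist, and even the ergodicity of the Liouville measure in rank one is an old problem \cite{BK}. For recent work on it, including the case of surfaces, see \cite{RRW,LL,Lef}. We know of no earlier bound $c\epsilon^\alpha$, $\alpha<1$, for the spectral gap of $\Lc^\epsilon$ that holds on all rank one manifolds.

\medskip
{\bf Main Results.} Section \ref{examples} contains four examples which show what can be expected. In Section \ref{main} we prove that on every closed manifold of nonpositive curvature
$$\|T^\epsilon_t(1-\Pi)\|\le e^{\pi/2-c\sqrt\epsilon\,t}$$
for small $\epsilon$, where $\Pi$ is the projection onto the parallel functions (Theorem \ref{thm}). Thus the rate of the flat torus is the slowest that occurs. The effective motion is Brownian motion on $S^{n-1}/K$, and it describes the process from every starting point after a time of order $\epsilon^{-1/2}\log(1/\epsilon)$. The order of the spectral gap decides whether $M$ has rank one (Corollary \ref{cor}).

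The main estimate is proved in Section \ref{commutator}. In nonpositive curvature the length of a Jacobi field is convex, so its derivative increases. The usual way to exploit this is the Pestov identity \cite{PSU}. With noise that identity is dominated by a small part of the solution, which the hyperbolic directions have stretched to high frequency. We use a bounded function of the increasing quantity, so that this part counts only through its mass. Bounded functions of a conjugate operator, and the expansion of their commutators, come from scattering theory \cite{Mo,HSS}. The estimate produces a function which is almost parallel for the affine connection of $M$, and the affine holonomy group then finishes the proof. The preliminary energy estimates are of hypocoercive type \cite{Vi}.

In Section \ref{general} the same estimate gives an averaging theorem, with a rate, for an arbitrary elliptic perturbation of the velocity.

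\section{Four Examples}\label{examples}

If $\lambda$ is real and $\|(\Lc^\epsilon-i\lambda)f\|\le\gamma\|f\|$, then $\|T^\epsilon_tf\|\ge(1-\gamma t)\|f\|$. Such a function therefore needs a time of order at least $1/\gamma$ to relax.

\medskip
{\bf Example 1.} On the round sphere let $Y$ be a nonzero Killing field and $f(v)=\ip vY$. Then $\Lc^\epsilon f=-(n-1)\epsilon f$, although the only parallel functions are the constants. Some assumption on the metric is needed.

\medskip
{\bf Example 2.} Let $M=M_1\times M_2$, with factors of rank one and of dimensions $n_1,n_2\ge2$. The parallel functions are the functions of the angle $\theta$ between $v$ and $TM_1$. On the time scale $1/\epsilon$ this angle has generator
$$\partial_\theta^2+\big((n_2-1)\cot\theta-(n_1-1)\tan\theta\big)\partial_\theta .$$

\medskip
{\bf Example 3.} Let $M=(\R/2\pi\mathbb Z)\times M'$. Denote by $z$ the first coordinate and put $\zeta=\ip v{\partial_z}$. For $\phi\in C_c^\infty(\R)$ with $\phi(0)=1$ let
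$$f=e^{iz}\phi\big((1-\zeta)/\sqrt\epsilon\big).$$
Then $\Pi f=0$ and $Xf=i\zeta f$. On functions of $\zeta$ we have $\Delta_V=(1-\zeta^2)\partial_\zeta^2-(n-1)\zeta\partial_\zeta$. Hence $\|(\Lc^\epsilon-i)f\|\le C\sqrt\epsilon\|f\|$, and the exponent in Theorem \ref{thm} cannot be improved.

\medskip
{\bf Example 4.} Let $M$ be a nonpositively curved surface of genus at least two which contains a flat cylinder $S^1\times(-1,1)$. There $X=\cos\theta\,\partial_z+\sin\theta\,\partial_r$ and $\Delta_V=\partial_\theta^2$. Take a nonzero odd $\phi\in C_c^\infty(-1,1)$. The function $f=\phi(r)\phi(\epsilon^{-1/3}\theta)$ has mean zero, and $\|\Lc^\epsilon f\|\le C\epsilon^{1/3}\|f\|$. So even in rank one the relaxation time can grow like a power of $1/\epsilon$.

\section{Weak Perturbation of Geodesic Flows}\label{main}

From now on $M$ has nonpositive sectional curvature. Functions are complex valued. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_1$ for the full $H^1$ norm on $SM$. In this section and the next, the positive constants $c,C$ depend only on $M$.

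Let $\nabla_Vf$ be the gradient of $f$ along the fibre, and $Df$ its horizontal gradient. At $v\in S_xM$ both lie in $T_xM$. We write
$$Df=(Xf)\,v+\nabla_Hf ,$$
so that $\nabla_Vf$ and $\nabla_Hf$ are orthogonal to $v$. Let $-\dv_V$ and $-\dv_H$ be the adjoints of $\nabla_V$ and $\nabla_H$. On vectors $X$ acts by covariant differentiation along geodesics. With $R=R(\cdot,v)v\le0$, the structure equations are \cite[Lemma 2.1]{PSU}
\begin{equation}\label{structure}
[X,\nabla_V]=-\nabla_H,\qquad [X,\nabla_H]=R\nabla_V,\qquad \dv_H\nabla_V-\dv_V\nabla_H=(n-1)X .
\end{equation}
In particular $[X,D]=R\nabla_V$. Since parallel transport is an isometry of the fibres, $D$ commutes with $\Delta_V$, which acts on $T_xM$-valued functions componentwise. The last equation in \eqref{structure} gives
\begin{equation}\label{contact}
|\ip{Xf}f|\le2\|\nabla_Vf\|\,\|\nabla_Hf\| .
\end{equation}
The $X$-derivative of the pointwise product of $\nabla_Vf$ and $\nabla_Hf$ has integral zero. This gives the Pestov identity: for real $\lambda$ and $r=(X-i\lambda)f$,
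\begin{equation}\label{pestov}
\|\nabla_Hf\|^2-\ip{R\nabla_Vf}{\nabla_Vf}=\mathcal P(r,f),\qquad
\mathcal P(r,f):=\re\ip{\nabla_Vr}{\nabla_Hf}+\re\ip{\nabla_Hr}{\nabla_Vf}.
\end{equation}
Here we used $\mathcal P(if,f)=0$. For any smooth $r$, integration by parts and \eqref{structure} show that
\begin{equation}\label{pestov-bound}
|\mathcal P(r,f)|\le C\|r\|\,\big(\|\nabla_VDf\|+\|Df\|\big).
\end{equation}

Let $U_t=e^{tX}$ be composition with the geodesic flow. The group $K$ is compact, by Lemma \ref{holonomy} below. Let $du$ be the probability measure on $P$ built from the volume of $M$ and the Haar measure of $K$. The orthogonal projection onto the parallel functions is
$$\Pi f(ue)=\int_Pf(u'e)\,du' .$$
It commutes with $\Delta_V$, and $X\Pi=\Pi X=0$. We identify its range with the space of $K$-invariant functions on $S^{n-1}$. On this space $T_t^\epsilon$ is the spherical heat semigroup $e^{\epsilon t\Delta}$.

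\begin{theorem}\label{thm}
Let $M$ be a closed connected manifold of nonpositive sectional curvature and of dimension $n\ge2$. There are $c,\epsilon_0>0$ such that for $0<\epsilon\le\epsilon_0$, $t\ge0$ and $f\in L^2(SM)$,
$$\|T_t^\epsilon f-e^{\epsilon t\Delta}\Pi f\|\le e^{\pi/2-c\sqrt\epsilon\,t}\,\|f-\Pi f\| .$$
\end{theorem}

\begin{proof}
Lifting functions to a finite normal cover commutes with $T^\epsilon_t$ and with $\Pi$. By Lemma \ref{holonomy} we may therefore assume that the Euclidean de Rham factor $\R^b$, $b\ge0$, acts on $M$ through a torus, generated by parallel vector fields. The Fourier decomposition for this action is
$$\ker\Pi=\HH_0\oplus\bigoplus_{j\ne0}\HH_j .$$
Here $j$ runs over a lattice in $\R^b$, and $\ip{Df}Z=i\ip jZf$ pointwise for $f\in\HH_j$ and $Z\in\R^b$. The projections onto these spaces commute with $X$ and $\Delta_V$.

We use Wei's form of the Gearhart--Pr\"uss theorem \cite{Wei}. If $\Lc$ generates a contraction semigroup on a Hilbert space, and $\|(\Lc-i\lambda)f\|\ge\gamma\|f\|$ for all real $\lambda$ and all $f$ in its domain, then $\|e^{t\Lc}\|\le e^{\pi/2-\gamma t}$.

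Let $\kappa\in(0,1)$ be a small number, to be fixed in terms of $M$. For $\epsilon\le\kappa^4$ put
\begin{equation}\label{parameters}
\gamma=\kappa^2\sqrt\epsilon,\qquad k=\sqrt{\gamma/\epsilon},\qquad\text{so that}\qquad k\ge1,\quad \gamma k^2=\kappa^4 .
\end{equation}
Suppose that the hypothesis of Wei's theorem fails on some $\HH_j$, for some $\lambda$. Let $L=\Lc^\epsilon-i\lambda$. By \eqref{structure} and H\"ormander's theorem \cite{Ho67}, $L$ and $L^*=-X+\epsilon\Delta_V+i\lambda$ are subelliptic and have compact resolvent. So the least singular value $\sigma$ of $L$ on $\HH_j$ is attained, and there are $f,f^*\in\HH_j$ with
\begin{equation}\label{pair}
Lf=\sigma f^*,\qquad L^*f^*=\sigma f,\qquad \|f\|=\|f^*\|=1,\qquad0\le\sigma\le\gamma .
\end{equation}
(If $Lf=0$ then $\nabla_Vf=0$, and we may take $f^*=f$.) Iterating the subelliptic estimate shows that $f$ and $f^*$ are smooth.

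Lemma \ref{euclid} below gives $|j|\le C\kappa^4$. Hence $j=0$ if $\kappa$ is small. Lemma \ref{apriori} gives
$$\|\nabla_Vf\|+\|\nabla_Hf\|\le Ck,\qquad\|(X-i\lambda)f\|\le C\sqrt\gamma\le C\kappa .$$
Set $h=\kappa/(k+|\lambda|)$, so that $h\|f\|_1\le C\kappa$. Let $G$ and $B$ be the operators of Proposition \ref{key} for this $h$. Since $G$ is self-adjoint, $\re\ip{i\lambda f}{Gf}=0$. By \eqref{key-a} we have $\|\nabla_VGf\|\le Ck$, and so
$$\re\ip{Xf}{Gf}=\sigma\re\ip{f^*}{Gf}+\epsilon\re\ip{\nabla_Vf}{\nabla_VGf}\le C\gamma .$$
By \eqref{key-b} there is $t\in[0,1]$ for which $w=U_tBf$ satisfies
\begin{equation}\label{w-horizontal}
\|\nabla_Hw\|\le C\frac{\sqrt\gamma}h+C\sqrt\kappa\le C\kappa\frac{|\lambda|}k+C\sqrt\kappa .
\end{equation}
The operator $U_t$ commutes with $X$. By \eqref{structure} it increases $\|\nabla_V\cdot\|+\|\nabla_H\cdot\|$ by at most a constant factor. Thus \eqref{key-a} also gives
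\begin{equation}\label{w-other}
\|w-U_tf\|\le C\kappa,\qquad\|(X-i\lambda)w\|\le C\kappa,\qquad\|\nabla_Vw\|\le Ck .
\end{equation}
Apply \eqref{contact} to $w$. For small $\kappa$ we have $\|w\|\ge1/2$, and we obtain
$$|\lambda|\le C\kappa+C\kappa|\lambda|+C\sqrt\kappa\,k .$$
Hence $|\lambda|\le k$ if $\kappa$ is small. Now \eqref{w-horizontal} and \eqref{w-other} yield
$$\|Dw-i\lambda wv\|\le C\sqrt\kappa .$$
The average $w_0$ of $w$ over the torus satisfies the same inequality. It lies within $C\kappa$ of $U_tf$, which is a unit vector of $\HH_0\subset\ker\Pi$. By Lemma \ref{poincare},
$$1-C\kappa\le\|w_0-\Pi w_0\|\le C\sqrt\kappa .$$
This is false for small $\kappa$. The theorem follows with $c=\kappa^2$ and $\epsilon_0=\kappa^4$.
\end{proof}

Recall that $M$ has {\it rank one} if along some geodesic the only parallel Jacobi fields are the multiples of the velocity. The spectral gap of $\Lc^\epsilon$ is the least value of $-\re z$ over its nonzero eigenvalues $z$.

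\begin{corollary}\label{cor}
For all sufficiently small $\epsilon$ the following hold.
\begin{enumerate}
\item For $t\ge1$ and $f\in L^2(SM)$,
$$\sup_{v\in SM}\big|T^\epsilon_tf(v)-e^{\epsilon t\Delta}\Pi f(v)\big|\le C\epsilon^{-n/2}e^{-c\sqrt\epsilon\,t}\|f\| .$$
\item If $M$ has rank one, the spectral gap is at least $c\sqrt\epsilon$. The total variation mixing time, from any starting point, is at most $C\epsilon^{-1/2}\log(1/\epsilon)$.
\item Otherwise the spectral gap equals $\ell(\ell+n-2)\epsilon$, where $\ell$ is the least positive degree of a nonzero $K$-invariant spherical harmonic.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first statement it suffices to show that $\|T^\epsilon_{t_0}f\|_\infty\le C\epsilon^{-n/2}\|f\|$ for some fixed $t_0\le1$. Centre Darboux coordinates $(z,y)\in\R\times\R^{2n-2}$ at a given point, so that the contact form of $SM$ is the standard left invariant form of the Heisenberg group and $X=\partial_z$. Finitely many charts and their left translates do this uniformly in the point. Locally $\Delta_V=\sum_{a\ge1}V_a^2+V_0$ with $V_a=\sum_lc_{al}E_l$, where the $E_l$ are the standard left invariant fields spanning the kernel of the form. The function
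$$F(t,z,y)=T_t^\epsilon f(t_0-t+\epsilon z,\sqrt\epsilon\,y)$$
solves $\partial_tF=\sum_{a\ge1}\tilde V_a^2F+\sqrt\epsilon\,\tilde V_0F$, where $\tilde V_a=\sum_lc_{al}(t_0-t+\epsilon z,\sqrt\epsilon\,y)E_l$.

These coefficients are smooth in $\sqrt\epsilon\ge0$. H\"ormander's condition holds also at $\epsilon=0$, because the $V_a$ and $[X,V_a]$ span the kernel of the contact form. The interior estimates are therefore uniform, and $|F(t_0,0,0)|$ is bounded by a constant times the $L^2$ norm of $F$ on a fixed box. The change of variables has Jacobian $\epsilon^n$, which gives the claim.

By the Berger--Simons theorem \cite{Si}, $K$ is transitive on $S^{n-1}$ unless the universal cover is reducible or is symmetric of rank at least two. In those two cases it is not transitive. By rank rigidity \cite{Ba,BS}, they are exactly the cases in which $M$ does not have rank one. In rank one, then, $\Pi f$ is the mean of $f$, and the second statement follows. The third holds because $\ell(\ell+n-2)\epsilon<c\sqrt\epsilon$ for small $\epsilon$.
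\end{proof}

\subsection{Linear and Affine Holonomy}

Write the de Rham decomposition of the universal cover as $\R^b\times M_1\times\dots\times M_r$. The holonomy group of a closed manifold need not be compact \cite{Wi}. In nonpositive curvature it is, by the following known argument.

\begin{lemma}\label{holonomy}
The group $K$ is compact. There is a finite normal cover of $M$ to which the constant vector fields of $\R^b$ descend, and on which they generate the action of a torus.
\end{lemma}

\begin{proof}
By Eberlein's theorem \cite{Eb}, the deck transformations which translate $\R^b$ and fix the other factors form a lattice in $\R^b$. This lattice is a normal subgroup. The linear parts on $\R^b$ of all deck transformations preserve it, so they form a finite group. Pass to a finite normal cover for which these linear parts are trivial and the factors $M_i$ are not permuted. This proves the second statement.

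The holonomy group of the cover has finite index in $K$. It lies between the product of the holonomy groups $K_i$ of the $M_i$, which are compact \cite[Ch.~IV]{KN}, and the product of their normalisers. Suppose $K_i$ has infinite index in its normaliser. Then some nonzero skew matrix $J$ commutes with $K_i$ and is orthogonal to its Lie algebra. By irreducibility $J$ is a multiple of a parallel complex structure, and the orthogonality says that the Ricci form vanishes. A Ricci flat manifold of nonpositive curvature is flat, which is a contradiction.
\end{proof}

\begin{lemma}\label{poincare}
On the cover given by Lemma \ref{holonomy},
$$\|f-\Pi f\|\le C\|Df-i\lambda fv\|$$
for all real $\lambda$ and all smooth $f$ invariant under the torus. For $\lambda=0$ the inequality holds for all smooth $f$.
\end{lemma}

\begin{proof}
Choose $u_0$ so that $u_0e_1,\dots,u_0e_b$ span the Euclidean factor. On $P\times\R^n$, with points $(u,a)$, let $\mathcal W$ be the family of complete vector fields
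$$H_i+\partial_{a_i}\quad(1\le i\le n),\qquad\partial_{a_i}\quad(1\le i\le b).$$
A curve tangent to the span of the first $n$ fields consists of the horizontal lift and the development of a curve in $M$. By the orbit theorem \cite{Su} it stays in one orbit of $\mathcal W$.

The restricted affine holonomy group of a complete irreducible manifold of dimension at least two contains all translations \cite[Ch.~IV, \S7]{KN}. So every tangent vector of $M_i$ is the endpoint of the development of a loop with trivial parallel transport. It follows that the orbit of $(u_0,0)$ contains $\{u_0\}\times\R^n$. By the definition of $P$, it is then all of $P\times\R^n$.

Let $\Omega=P\times[0,1]^n$. We claim that for some compact set $\Omega'$, and every smooth function $F$ with values in a Hilbert space,
\begin{equation}\label{chow}
\iint_{\Omega\times\Omega}|F(y)-F(y')|^2\,dy\,dy'\le C\sum_{W\in\mathcal W}\int_{\Omega'}|WF|^2 .
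\end{equation}
Fix $y_0,y_0'\in\Omega$. Consider the compositions $\Psi_{\bf t}$ of flows of fields in $\mathcal W$, with a vector of times $\bf t$. Countably many maps ${\bf t}\mapsto\Psi_{\bf t}(y_0)$ cover $P\times\R^n$, so by Sard's theorem one of them is somewhere a submersion. After composing with further flows, we may assume that its value there is $y_0'$. Then $(y,{\bf t})\mapsto(y,\Psi_{\bf t}y)$ is locally a submersion onto a neighbourhood of $(y_0,y_0')$. For bounded $\bf t$, the integral of $|F(y)-F(\Psi_{\bf t}y)|^2$ over $y$ near $y_0$ is bounded by the right side of \eqref{chow}. Integrating in $\bf t$ and using a finite cover of $\Omega\times\Omega$ proves the claim.

Define $F$, with values in $L^2(S^{n-1})$, by $F(u,a)(e)=\exp(-i\lambda\ip ea)f(ue)$. Then
$$(H_i+\partial_{a_i})F=\exp(-i\lambda\ip ea)\,\ip{Df-i\lambda fv}{ue_i},\qquad v=ue .$$
If $f$ is invariant under the torus then $H_iF=0$ for $i\le b$. If $\lambda=0$ then $\partial_{a_i}F=0$. In both cases the right side of \eqref{chow} is at most $C\|Df-i\lambda fv\|^2$. Hence, for some $a$, the function $F(\cdot,a)$ is within $C\|Df-i\lambda fv\|$ of a constant in $L^2(P;L^2(S^{n-1}))$. Multiplying by $\exp(i\lambda\ip ea)$, we see that the same is true of $u\mapsto f(u\,\cdot)$. The constant nearest to this function is $\Pi f$.
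\end{proof}

\subsection{Energy Estimates}

In the next two lemmas we assume \eqref{parameters} and \eqref{pair}. The equation for $f^*$ is the equation for $f$ with the signs of $X$ and $\lambda$ changed. Every estimate below therefore holds also with $f$ and $f^*$ exchanged.

\begin{lemma}\label{apriori}
We have $\|\nabla_Vf\|\le k$, $\|\nabla_Hf\|\le Ck$ and $\|(X-i\lambda)f\|\le C\sqrt\gamma$.
\end{lemma}

\begin{proof}
The real part of $\ip{Lf}f$ gives $\epsilon\|\nabla_Vf\|^2\le\gamma$, which is the first bound. Put $\eta=k+\|\nabla_Hf\|+\|\nabla_Hf^*\|$. By \eqref{structure},
$$\re\ip{\nabla_VLf}{\nabla_Vf}=\re\ip{\nabla_Hf}{\nabla_Vf}-\epsilon\|\Delta_Vf\|^2 .$$
Hence
\begin{equation}\label{second-vertical}
\epsilon\|\Delta_Vf\|^2\le k\eta,\qquad\|(X-i\lambda)f\|\le\gamma+\sqrt{\epsilon k\eta}.
\end{equation}
The imaginary part of $\ip{Lf}f$ and \eqref{contact} give $|\lambda|\le3k\eta$. Thus $\|Df\|+\|Df^*\|\le Ck\eta$. Next,
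$$\re\ip{DLf}{Df}=-\epsilon\|\nabla_VDf\|^2-\re\ip{R\nabla_Vf}{\nabla_Hf}.$$
Since $\epsilon\le\gamma$ and $\gamma k^2\le1$, this implies
$$\epsilon\|\nabla_VDf\|^2+\epsilon\|Df\|^2\le Ck\eta+C\gamma k^2\eta^2\le C\eta^2 .$$
Use \eqref{pestov} with $r=\sigma f^*-\epsilon\Delta_Vf$, and bound the contribution of the second term by \eqref{pestov-bound}. We get
$$\|\nabla_Hf\|^2\le2\gamma k\eta+C\sqrt{k\eta}\,\eta .$$
Together with the same bound for $f^*$, this gives $\eta^2\le Ck^{1/2}\eta^{3/2}$, so $\eta\le Ck$. The last assertion follows from \eqref{second-vertical}.
\end{proof}

\begin{lemma}\label{euclid}
If $f,f^*\in\HH_j$, then $|j|\le C\gamma k^2$.
\end{lemma}

\begin{proof}
Let $j\ne0$ and let $Z$ be the parallel field $j/|j|$. Put
$$\zeta=\ip vZ,\qquad\rho=|\nabla_V\zeta|=\sqrt{1-\zeta^2},\qquad m=|j|-\lambda\zeta .$$
Let $W$ be differentiation along $\nabla_V\zeta$. Then $X\zeta=0$ and $\Delta_V\zeta=-(n-1)\zeta$. From \eqref{structure} and Bochner's formula on the sphere,
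$$[W,X]f=i|j|f-\zeta Xf,\qquad[\Delta_V,W]=-2\zeta\Delta_V+(n-3)W .$$
Consequently $w=Wf$ satisfies
\begin{equation}\label{Lw}
Lw=-imf+\sigma(W+\zeta)f^*-3\epsilon\zeta\Delta_Vf+(n-3)\epsilon w .
\end{equation}
Let $\phi$ be a real function of $\zeta$ which is Lipschitz on the sphere. The real part of $\ip{Lf}{\phi^2f}$ gives
\begin{equation}\label{weighted}
\|\nabla_V(\phi f)\|^2\le k^2\|\phi f\|\,\|\phi f^*\|+\|f\nabla_V\phi\|^2 .
\end{equation}
We shall compare the two quantities
$$\mu=\|mf\|+\|mf^*\|,\qquad\omega=k\big(\|\rho f\|+\|\rho f^*\|\big).$$

Integrating $\dv_V(\zeta\nabla_V\zeta)=n\rho^2-(n-1)$ against $|f|^2$ gives $n-1\le(n+2k)\|\rho f\|$. So $\omega\ge c$. Then \eqref{weighted} with $\phi=\rho$ gives $\|Wf\|+\|Wf^*\|\le C\omega$.

Integrating $Wm=-\lambda\rho^2$ against $|f|^2+|f^*|^2$ gives $|\lambda|\omega^2/k^2\le C\mu\omega$. If $|j|>2|\lambda|$, we have directly $\mu\ge|j|$ and $\omega\le2k$. In all cases
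\begin{equation}\label{lower}
(|j|+|\lambda|)\,\omega\le Ck^2\mu .
\end{equation}
By \eqref{weighted} and \eqref{lower},
$$\|\nabla_V(mf)\|\le k\mu+|\lambda|\omega/k\le Ck\mu .$$

Pair \eqref{Lw} with $w$ and integrate the term $\zeta\Delta_Vf$ by parts. The real part gives
$\epsilon\|\nabla_Vw\|^2\le C\mu\omega+C\gamma\omega^2+3\epsilon k\|\nabla_Vw\|$. Since $\epsilon k^2=\gamma$,
\begin{equation}\label{grad-w}
\epsilon\|\nabla_Vw\|^2\le C(\mu\omega+\gamma\omega^2).
\end{equation}
Pairing \eqref{Lw} with $mf$ in the same way gives
$$\|mf\|^2\le|\ip w{L^*(mf)}|+C\gamma\omega\mu .$$
A direct computation shows that
$$L^*(mf)=-\sigma mf^*+2\epsilon\Delta_V(mf)+\epsilon\lambda\big(2w-(n-1)\zeta f\big).$$
By \eqref{lower}, $\epsilon|\lambda|\omega^2\le C\gamma\omega\mu$. Therefore
$$\|mf\|^2\le C\gamma\omega\mu+C\epsilon k\mu\|\nabla_Vw\| .$$
Insert \eqref{grad-w} and add the corresponding bound for $f^*$. We find $\mu\le C\gamma\omega+C\sqrt{\gamma\omega\mu}$, so $\mu\le C\gamma\omega$. The lemma now follows from \eqref{lower}.
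\end{proof}

\section{A Bounded Monotone Observable}\label{commutator}

The following estimate concerns the unperturbed flow only.

\begin{proposition}\label{key}
For each $h\in(0,1]$ there are bounded operators $G$ and $B$ on $L^2(SM)$, with $G$ self-adjoint, which preserve $C^\infty(SM)$ and have the following properties. For every smooth function $f$ and every smooth vector field $Y$,
\begin{equation}\label{key-a}
\|G\|+\|B\|\le C,\qquad\|Bf-f\|\le Ch\|f\|_1,\qquad\|[Y,G]f\|+\|[Y,B]f\|\le C_Yh\|f\|_1 ,
\end{equation}
and
\begin{equation}\label{key-b}
\int_0^1\|\nabla_HU_tBf\|^2\,dt\le h^{-2}\re\ip{Xf}{Gf}+Ch\|f\|_1\|f\| .
\end{equation}
\end{proposition}

We first recall the calculus that we need. Let $\varphi_t$ be the geodesic flow. For a function $a$ on $T^*SM$, write $\dot a$ for its derivative along the lifted flow $\xi\mapsto\varphi_t^*\xi$. For an operator $T$, write $\dot T=[T,X]$, which is the derivative of $U_{-t}TU_t$ at $t=0$.

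Let $S^m$ be the class of symbols with $|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}(1+|\xi|)^{m-|\beta|}$, and $\Psi^m$ the corresponding class of semiclassical operators. Choose volume preserving charts and a subordinate partition $\sum\pi_l^2=1$. Put $\Op(a)=\sum\pi_l\,a^w(x,-ih\partial_x)\,\pi_l$, with the Weyl quantisation in each chart. Real symbols give symmetric operators. The Weyl symbol is invariantly defined modulo $h^2$ \cite[Ch.~9, 14]{Zw}. So for $a\in S^m$ and $a'\in S^0$,
\begin{equation}\label{weyl}
[\Op(a),X]-\Op(\dot a)\in h^2\Psi^{m-2},\qquad\Op(a')\Op(a)\Op(a')-\Op(aa'^2)\in h^2\Psi^{m-2}.
\end{equation}
The Fefferman--Phong inequality \cite[Theorem 18.6.8]{Ho} gives
\begin{equation}\label{FP}
\Op(a)\ge-C_ah^2\qquad\text{if }a\in S^2\text{ and }a\ge0 .
\end{equation}

Let $\Z$ be the set of operators in $\Psi^1$ whose principal symbol vanishes on the zero section. Such a symbol is a finite sum $\sum a_l\,\xi(Y_l)$ with $a_l\in S^0$ and smooth vector fields $Y_l$. The zero section is Lagrangian, so the Poisson bracket of two such symbols is again one. Hence
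\begin{equation}\label{Z}
\|Tf\|\le C_Th\|f\|_1\quad\text{and}\quad h^{-1}[T,T']\in\Z\qquad\text{for }T,T'\in\Z .
\end{equation}
Note that $hY\in\Z$ for every smooth vector field $Y$.

\begin{proof}[Proof of Proposition \ref{key}]
{\it Step 1: a convex symbol.} Consider the second order differential operator
$$N=-X^2-\int_0^1U_{-t}\Delta_VU_t\,dt .$$
Differentiating $\|\nabla_VU_tf\|^2$ twice with the help of \eqref{structure}, and using $R\le0$, we obtain
\begin{equation}\label{Nddot}
\ip{\ddot Nf}f\ge2\int_0^1\|\nabla_HU_tf\|^2\,dt .
\end{equation}
For a covector $\xi$ let $J_t$ be the vertical part of $\varphi_t^*\xi$. By \eqref{structure} it is a Jacobi field, and $J_0'$ is the horizontal part of $\xi$ orthogonal to $X$. The principal symbol of $N$ is
$$p(\xi)=\xi(X)^2+\int_0^1|J_s|^2\,ds ,$$
which is positive definite. Along the lifted flow $\xi(X)$ is constant, and each $t\mapsto|J_{t+s}|$ is convex. Therefore $\sqrt p$ is convex along the lifted flow.

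Choose a smooth convex increasing function $\psi$ on $[0,\infty)$, equal to $r^2$ on $[0,1]$ and affine for large $r$. Then $q=\psi(\sqrt p)$ satisfies
$$q\in S^1,\qquad\ddot q\ge0,\qquad q=p\ \text{ on }\{p\le1\}.$$
The operators $h^2N$ and $\Op(p)$ are real, symmetric, and have the same second order part. So their difference is $h^2$ times multiplication by a smooth function. Define
$$\Lambda=h^2N+\Op(q-p)\in\Op(q)+h^2\Psi^0,\qquad A=\dot\Lambda,\qquad Q=\dot A .$$
The operators $A$ and $Q$ are symmetric and belong to $\Z$.

\smallskip
{\it Step 2: a lower bound for $Q$.} Let $\chi_0\in C_c^\infty(\{p<1\})$ take values in $[0,1]$ and equal $1$ near the zero section. Put $\chi=\Op(\chi_0)$. By \eqref{weyl},
$$T:=Q-h^2\chi\ddot N\chi\in\Op\big((1-\chi_0^2)\ddot q\big)+h^2\Psi^0 .$$
So $T\ge-Ch^2$, by \eqref{FP}.

The full symbol of $T$ is $O(h^\infty)$ near the zero section, because $q=p$ and $\chi_0=1$ there. We can therefore choose a real $\theta_0\in S^0$, vanishing near the zero section, such that $\theta=\Op(\theta_0)$ satisfies $\|T-\theta T\theta\|\le Ch^3$. Since $\theta$ is bounded and belongs to $\Z$, we have $\|\theta f\|^2\le Ch\|f\|_1\|f\|$. It follows that
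\begin{equation}\label{Q-lower}
\ip{Qf}f\ge h^2\ip{\ddot N\chi f}{\chi f}-Ch^3\|f\|_1\|f\| .
\end{equation}

\smallskip
{\it Step 3: the operators $G$ and $B$.} The operator $A$ is symmetric and of first order on a closed manifold. It is therefore essentially self-adjoint. The unitary group $E_\tau=e^{i\tau A}$ preserves each Sobolev space, with at most exponential growth \cite[\S23.1]{Ho}. For a vector field $Y$ we have
\begin{equation}\label{duhamel}
[E_\tau,Y]=i\int_0^\tau E_s[A,Y]E_{\tau-s}\,ds ,
\end{equation}
and $[A,Y]\in\Z$. By \eqref{Z} and Gronwall's inequality, uniformly in $h$,
\begin{equation}\label{group}
\begin{gathered}
\|E_\tau f\|_1\le Ce^{C|\tau|}\|f\|_1,\qquad\|E_\tau f-f\|\le Ch|\tau|\,\|f\|_1,\\
\|[E_\tau,Y]f\|\le C_Yh|\tau|e^{C|\tau|}\|f\|_1 .
\end{gathered}
\end{equation}
Put
$$\beta(x)=e^{-x^2/2},\qquad g(x)=\int_0^x\beta(y)^2\,dy,\qquad G=g(A),\qquad B=\chi\,\beta(A).$$
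Let $\tau,\tau'$ be independent standard Gaussian variables, and $\Sigma=\tau+\tau'$. Then
$$\beta(A)=\E\,E_\tau,\qquad G=\E\,\frac{E_\Sigma-1}{i\Sigma}.$$
The functions $g$ and $\beta$ are bounded, and $1-\chi\in\Z$. So \eqref{key-a} follows from \eqref{Z} and \eqref{group}. We also get $\|\beta(A)f\|_1\le C\|f\|_1$.

\smallskip{\it Step 4: the commutator.} Let $\vartheta$ be uniform on $[0,1]$ and independent of $\tau,\tau'$. For smooth $f$ put
$$F_\Sigma(s)=\ip{E_{\Sigma/2+s}\,Q\,E_{\Sigma/2-s}f}f .$$
By \eqref{duhamel} with $Y=X$,
$$\ip{[G,X]f}f=\E\,F_\Sigma\big((\vartheta-\tfrac12)\Sigma\big),\qquad
\ip{Q\beta(A)f}{\beta(A)f}=\E\,F_\Sigma\big(\tfrac12(\tau-\tau')\big).$$
Given $\Sigma$, both arguments have mean zero. So the first order terms vanish when we expand $F_\Sigma$ at $s=0$.

The second derivative of $F_\Sigma$ is obtained by replacing $Q$ with $-[A,[A,Q]]$, which lies in $h^2\Z$. Hence, by \eqref{Z} and \eqref{group},
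$$|F_\Sigma''(s)|\le Ch^3e^{C(|\Sigma|+|s|)}\|f\|_1\|f\| .$$
Both expectations are therefore within $Ch^3\|f\|_1\|f\|$ of $\E F_\Sigma(0)$. Since $X$ is skew-adjoint, $\ip{[G,X]f}f=2\re\ip{Xf}{Gf}$. Applying \eqref{Q-lower} to $\beta(A)f$, we conclude that
$$2\re\ip{Xf}{Gf}\ge h^2\ip{\ddot NBf}{Bf}-Ch^3\|f\|_1\|f\| .$$
Together with \eqref{Nddot} this is \eqref{key-b}.
\end{proof}

\section{General Vertical Perturbations}\label{general}

For $\Delta_V$ the slow variable is a Markov process already before the limit is taken. For other perturbations it is not, and the effective generator is a true average.

Let $\B$ be a smooth diffusion operator on $SM$ which differentiates only along the fibres and is elliptic on each of them. Its drift is arbitrary. A frame $u\in P$ carries the restriction of $\B$ to a fibre into an operator $\B_u$ on $S^{n-1}$. The average
$$\bar\B=\int_P\B_u\,du$$
is an elliptic $K$-invariant diffusion operator on the sphere. On parallel functions it equals $\Pi\B$.

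\begin{theorem}\label{thm-general}
Let $M$ be as in Theorem \ref{thm}, and let $\alpha$ be sufficiently large. There is $C=C(M,\B,\alpha)$ such that for $0<\epsilon\le1$ and all smooth $g$,
$$\big\|(\alpha-\epsilon^{-1}X-\B)^{-1}g-(\alpha-\bar\B)^{-1}\Pi g\big\|\le C\epsilon^{1/6}\|g\|_1 .$$
\end{theorem}

\begin{proof}
Choose $\alpha$ so that $\re\ip{(\alpha-\B)F}F\ge c(\|F\|^2+\|\nabla_VF\|^2)$ on each fibre. Let $\|g\|_1=1$, and let $f$ be the first resolvent applied to $g$. It is smooth by hypoellipticity, and
\begin{equation}\label{resolvent}
Xf=\epsilon(\alpha f-\B f-g).
\end{equation}
Pairing with $f$ gives $\|f\|+\|\nabla_Vf\|\le C$.

Put $\eta=1+\|Df\|$. Pair \eqref{resolvent} with $\Delta_Vf$, and use \eqref{structure} and G\aa rding's inequality on the fibres. This gives $\epsilon\|\Delta_Vf\|^2\le C\eta$, and hence $\|Xf\|^2\le C\epsilon\eta$.

Next apply $D$ to \eqref{resolvent} and pair with $Df$. The commutator $[D,\B]$ is a second order operator along the fibres, so
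$$c\,\epsilon\|\nabla_VDf\|^2\le C\eta+C\epsilon\,(1+\|\Delta_Vf\|)\,\eta\le C\eta^2 .$$
By \eqref{pestov} and \eqref{pestov-bound} with $\lambda=0$, we get $\|\nabla_Hf\|^2\le C\eta^{3/2}$. Thus $\eta\le C$, that is, $\|f\|_1\le C$.

Apply Proposition \ref{key} with $h=\epsilon^{1/3}$. By \eqref{resolvent}, \eqref{key-a} and an integration by parts, $\re\ip{Xf}{Gf}\le C\epsilon$. So for some $t\in[0,1]$ the function $w=U_tBf$ satisfies
$$\|w-U_tf\|\le Ch,\qquad\|Xw\|\le Ch,\qquad\|\nabla_Hw\|^2\le Ch .$$
Lemma \ref{poincare} with $\lambda=0$, applied to the lift of $w$, gives $\|f-\Pi f\|\le C\epsilon^{1/6}$.

Finally apply $\Pi$ to \eqref{resolvent}:
$$(\alpha-\bar\B)\Pi f=\Pi g+\Pi\B(f-\Pi f).$$
The operator $\Pi\B$ is bounded from $L^2(SM)$ to $H^{-2}(S^{n-1})$, and $(\alpha-\bar\B)^{-1}$ is bounded from $H^{-2}(S^{n-1})$ to $L^2(S^{n-1})$. This completes the proof.
\end{proof}

Some questions remain. The exponent $1/2$ of Theorem \ref{thm} is attained by every product with a circle, but we have not determined the best exponent for manifolds of rank one. By Example 4 it lies between $1/3$ and $1/2$. We do not claim that the exponent in Theorem \ref{thm-general} is optimal. Our results also concern only the velocity $u_te_1$ in \eqref{sde}. To find the slow variables of the whole frame one would need to know the first integrals of the frame flow, and the convexity used here does not determine them.

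\end{document}
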